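\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\NN}{\mathcal N}
\newcommand{\SSS}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathsf T}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}{\nabla_{\!\theta}}
\newcommand{\les}{\lesssim}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the soliton resolution of Wave Maps at a finite time singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution at finite time singularities of wave maps from $\R^{2+1}$ to a compact homogeneous space, for example a sphere. No symmetry is assumed and the energy is arbitrary. The resolution holds continuously in time, and not only along a well chosen sequence of times. The main step is a rigidity statement: a concentration of energy which is at rest at one scale is at rest at all smaller scales.
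\end{abstract}

\maketitle

\section{Introduction}

Let $\NN$ be a compact Riemannian manifold, isometrically embedded in $\R^d$, with second fundamental form $\SSS$. We give $\R^{2+1}$ the metric $m=\mathrm{diag}(-1,1,1)$ and write $\pr=(\pr_t,\nabla)$, $\Box=\pr^\alpha\pr_\alpha$ and $Q(f,g)=\pr^\alpha f\cdot\pr_\alpha g$. A map $\phi$ with values in $\NN$ is a wave map if
\begin{equation}\label{wm}
\Box\phi^a=-\SSS^a_{bc}(\phi)\,Q(\phi^b,\phi^c).
\end{equation}
We call $\phi$ classical if it is smooth, and constant for large $|x|$. The energy $\frac12\int|\pr\phi|^2dx$ is conserved and is invariant under scaling.

\begin{definition}
$\NN$ is homogeneous if its isometry group acts transitively.
\end{definition}

Spheres, projective spaces and compact Lie groups with a left invariant metric are examples. The Killing fields $K$ of such a manifold span every tangent space, and each of them gives a conservation law
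\begin{equation}\label{noether}
\pr^\alpha\langle K(\phi),\pr_\alpha\phi\rangle=0 .
\end{equation}

\begin{definition}
A harmonic sphere is a nonconstant harmonic map $\R^2\to\NN$ of finite energy. A soliton of velocity $v$, $|v|<1$, is a wave map $U$ obtained from a harmonic sphere by a Lorentz boost, so that $(\pr_t+v\cdot\nabla)U=0$.
\end{definition}

Global regularity for data small in the critical Sobolev norm was proved in high dimensions by Tao for spheres, and by Klainerman and Rodnianski \cite{KR} for a class of targets which includes the homogeneous spaces. In dimension two, where the critical norm is the energy, it is due to Tao \cite{T} and Tataru \cite{Ta}. Large solutions can blow up \cite{KST,RS,RR}. Sterbenz and Tataru \cite{ST1,ST2} showed that a singularity always produces at least one soliton. The soliton resolution conjecture asserts that it produces nothing else.

For equivariant maps the conjecture was proved along a sequence of times by C\^ote \cite{C} and Jia--Kenig \cite{JK}, and for all times by Jendrej--Lawrie \cite{JL}. Without symmetry, Grinis \cite{G} obtained a decomposition for sphere targets along a sequence of times and strictly inside the light cone. Duyckaerts, Jia, Kenig and Merle \cite{DJKM2} proved the full statement for the target $S^2$ when the energy is slightly above that of one soliton. They single out two obstacles to the general case: energy may concentrate on the light cone, and solitons may collide between the good times. We remove both.

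It is convenient to reverse time, so that the singularity is approached as $t\downarrow0$.

\begin{main}
Let $\NN$ be compact and homogeneous, and let $\phi$ be a classical wave map on $(0,1]\times\R^2$. There are a finite set $\mathcal X\subset\R^2$ and finite energy data $(\phi_0^*,\phi_1^*)$ such that every sequence $t_n\downarrow0$ has a subsequence along which
\begin{equation}\label{res}
\Big\|\pr\phi(t_n)-(\phi_1^*,\nabla\phi_0^*)-\sum_{j=1}^J\frac1{\lambda_{j,n}}(\pr U_j)\Big(0,\frac{\cdot-x_{j,n}}{\lambda_{j,n}}\Big)\Big\|_{L^2(\R^2)}\to0 .
\end{equation}
Here the $U_j$ are solitons with velocities $v_j$, $\lambda_{j,n}=o(t_n)$, $x_{j,n}=x_j+t_nv_j+o(t_n)$ with $x_j\in\mathcal X$, and for $i\ne j$
\[
\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|x_{i,n}-x_{j,n}|}{\lambda_{i,n}}\to\infty .
\]
\end{main}

\begin{remark}
Since the sequence is arbitrary, the distance from $\pr\phi(t)-(\phi_1^*,\nabla\phi_0^*)$ to the set of sums of decoupled solitons tends to zero as $t\to0$. This is the form in which continuous in time bubbling is known for the harmonic map flow \cite{JLS}. We do not claim that the $U_j$ are independent of the sequence; compare \cite{EM,CHS}. For global solutions we obtain the decomposition at all large times only inside the cone, see Remark \ref{global}.
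\end{remark}

For the energy critical semilinear wave equation, resolution along a sequence of times without symmetry is due to \cite{DJKM1}. The recent preprint \cite{X} treats prescribed times in dimension three, by comparing them with good times through a self-similar energy. We also make such a comparison. In dimension two it meets a specific difficulty: a slowly expanding soliton has a tail like $t\,e^{i\theta}/r$, which does not radiate and has the same energy at every scale. Sections \ref{s:doubling} and \ref{s:main} deal with these tails.

\section{Notation, multilinear estimates and main proposition}

Throughout, $E$ bounds the energy, and constants may depend on $E$ and $\NN$. We write $r=|x|$, $z=r/|t|$ and $X=\pr_t+(x/t)\cdot\nabla$, and $\ang=r^{-1}\pr_\theta$. For a function $f$ put
\[
e[f]=\tfrac12|\pr f|^2,\qquad e_\pm[f]=\tfrac12(e[f]\pm f_t\cdot f_r),\qquad Q[f]=Q(f,f),
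\]
so that $4e_+[f]=|f_t+f_r|^2+|\ang f|^2$. We omit $f$ when $f=\phi$. The \emph{energy inequality} bounds the energy on a spacelike surface by the energy on any spacelike surface which determines it. In particular, fixed time energies and space-time averages of $e$ control each other on slightly larger sets.

Let $\TT_{\alpha\beta}[f]=\pr_\alpha f\cdot\pr_\beta f-\frac12m_{\alpha\beta}Q[f]$. For a vector field $Z$ set $B_Z[f]=-\TT^{\alpha\beta}\pr_\alpha Z_\beta$. Then
\begin{equation}\label{stress}
\pr_t(\TT_{0\beta}Z^\beta)-\pr_i(\TT_{i\beta}Z^\beta)=B_Z[f]-\Box f\cdot Zf ,
\end{equation}
and the last term vanishes for a wave map. For $Z_\Phi=\Phi_t\pr_t-\nabla\Phi\cdot\nabla$,
\begin{equation}\label{hess}
B_{Z_\Phi}[f]=\pr^\alpha f\cdot\pr^\beta f\,\pr_\alpha\pr_\beta\Phi-\tfrac12\Box\Phi\,Q[f].
\end{equation}
If $\Phi$ is convex, this is nonnegative modulo a multiple of $Q[f]$. For $\varrho=(t^2-r^2)^{1/2}$ we have $Z_\varrho=(t/\varrho)X$ and
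\begin{equation}\label{mono}
B_{Z_\varrho}[f]=-t^2\varrho^{-3}|Xf|^2 ,
\end{equation}
which is the monotonicity formula of \cite{ST2}.

Let $P_k$, $k\in\mathbf Z$, be the spatial Littlewood--Paley projections. We also need a version with compactly supported kernels. For $k\in\R$, let $R_k$ be the convolution in $x$ with $4^k\varphi(2^kx)$. Here $\varphi\in C_c^\infty(|x|<1)$ is real and radial, has ten vanishing moments, and is normalized by $\int R_k^2\,dk=1$. We write $\Pi_k=\int_{-\infty}^kR_l^2\,dl$ and $w_k=R_k\phi$.

We use the spaces $S$, $N$ of \cite{T,Ta,ST1} only through the next theorem. A subscript $k$ on $f$, $g$, $h$, $F$ or $\psi$ indicates frequency $2^k$.

\begin{theorem}\label{ST}
There are translation invariant spaces $S$, $N$, with $S$ an algebra, and $\delta>0$, such that the following hold. In (b)--(d) the dyadic functions have unit norm in $S$ or $N$.
\begin{enumerate}
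\item[(a)] $\|\pr f_k\|_{L^\infty L^2}\les\|f_k\|_S$ and $|\iint\pr f_k\cdot F_k|\les\|f_k\|_S\|F_k\|_N$.
\item[(b)] $\|P_l(fF_k)\|_N\les2^{-\delta(l-k)_+}\|f\|_S$. If $Z\in C_c^\infty$, then $Z\in S$ and $\|P_l(Zf_k)\|_S\les_Z2^{-\delta|l-k|}2^{\delta(-k)_+}$.
\item[(c)] For $k_1\le k_2$, $\|P_lQ(f_{k_1},g_{k_2})\|_N\les2^{-\delta(k_2-l)}$ and
\[\|P_lQ(f_{k_1},g_{k_2})\|_{L^2L^2}\les2^{k_1/2}2^{-(\frac12+\delta)(k_2-l)}.\]
\item[(d)] $\|P_l(f_{k_1}Q(g_{k_2},h_{k_3}))\|_N\les2^{-\delta(\max k_i-l)_+}2^{-\delta(k_1-\min(k_2,k_3))_+}$.
\end{enumerate}
Let $\psi$ be a classical wave map of energy at most $E$ on a bounded interval $I\ni t_0$, and suppose that its dispersion $\eta=\sup_k\|P_k\psi\|_{L^\infty(I\times\R^2)}$ is small in terms of $E$. Then $\psi$ extends smoothly beyond $\bar I$. For any small fixed $\delta_0>0$ and $c_k^2=\sum_l2^{-\delta_0|k-l|}\|P_l\pr\psi(t_0)\|_{L^2}^2$, we have on $I$
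\begin{equation}\label{env}
\|\psi_k\|_S+\|P_k\SSS(\psi)\|_S\les c_k,\qquad \|Q(\psi_k,\psi_l)\|_N\les2^{C|k-l|}\eta^\delta .
\end{equation}
\end{theorem}

Parts (b)--(d) are contained in \cite[Proposition 2.3]{ST1}; the bound for $Zf_k$ follows from the product and energy estimates there. The duality in (a) is \cite[(94)]{T}. Its proof allows a time derivative, because $S$ controls $\pr_tf_k$ in $L^\infty L^2$ and $\dot X^{0,1/2,\infty}$, and null frame atoms have modulation $\les2^k$. The statements on $\psi$ are \cite[Theorem 1.3, Proposition 3.4]{ST1}, combined with the structure theorem for wave maps of finite $S$ norm in \cite[\S3]{ST1}. Small energy implies small dispersion.

Our main estimate concerns a concentration of energy which is at rest at the scale $R_n$.

\begin{proposition}[Main Proposition]\label{mainprop}
There is $\eps_0=\eps_0(E,\NN)>0$ with the following property. Let $\phi_n$ be smooth wave maps on $\{|t|,|x|\le R_n\}$, $R_n\to\infty$, with energy at most $E$ at each time. Put
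\[
\kappa_n(\tau)=\frac1\tau\iint_{|t|,|x|\le\tau}|\pr_t\phi_n|^2,\qquad \mathfrak t_n(\tau)=\int_{\tau\le|x|\le R_n}e[\phi_n](0,x)\,dx .
\]
Assume that $\mathfrak t_n(1)\le\eps_0$, that $\kappa_n(R_n)\to0$, and that $\mathfrak t_n(R_n/L)\to0$ for every $L$. Then, for each $\tau\ge1$,
\[
\kappa_n(\tau)\to0,\qquad\limsup_n\mathfrak t_n(\tau)\les\tau^{-3/2}.
\]
\end{proposition}

We deduce from it the next two statements, in which $\phi$ is as in the Main Theorem.

\begin{proposition}\label{inside}
There is $z_*=z_*(E,\NN)<1$ such that every sequence $t_n\downarrow0$ has a subsequence along which, for each $\gamma<1$, $\pr\phi(t_n)$ differs by $o(1)$ in $L^2(|x|\le\gamma t_n)$ from a sum of solitons as in \eqref{res}, with $x_j=0$ and $|v_j|\le z_*$.
\end{proposition}

\begin{proposition}\label{null}
If $z_*<z_1<1$, then $\int_{z_1\le z\le1}e(t,x)\,dx\to0$ as $t\to0$.
\end{proposition}

These imply the Main Theorem. Indeed, by the small energy theory, $\phi$ extends smoothly to $t=0$ outside a finite set $\mathcal X$ (see \cite{ST2}), and we call its data there $(\phi_0^*,\phi_1^*)$. Suppose that $0\in\mathcal X$. The energy in $|x|\le t+h$ increases with $t$, and so
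\begin{equation}\label{ext}
\int_{t\le|x|\le t+h}e(t,x)\,dx\to0\qquad\text{as }(t,h)\to0 .
\end{equation}
Hence $\pr\phi(t)\to(\phi_1^*,\nabla\phi_0^*)$ in $L^2$ outside the cones with vertices in $\mathcal X$. Inside each cone we apply the two propositions.

In Section \ref{s:freq} we show that \eqref{stress} can be localized in frequency. Section \ref{s:doubling} bounds the field near a group of solitons by the field further away. Section \ref{s:main} proves the Main Proposition, and Sections \ref{s:inside} and \ref{s:null} prove Propositions \ref{inside} and \ref{null}.

\section{Localization in frequency}\label{s:freq}

The first lemma says that the flux of energy through the frequency $2^k$ is small and depends only on nearby frequencies. The use of a commutator is borrowed from \cite{CET}.

\begin{lemma}\label{flux}
Let $\psi$ be as in Theorem \ref{ST}, $|I|\les1$, and $w_k=R_k\psi$. Let the vector fields $Z_k$ and the functions $h^k$, $k\ge0$, be supported in a fixed compact subset of the interior of $I\times\R^2$, with $Z_0=0$. Let $\|\cdot\|$ be a $C^m$ norm with $m$ large, and let $\|Z_k\|$ be bounded. Then, for some $\delta_1>0$,
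\begin{align}
\|P_k\Box\psi\|_{L^2L^2}&\les2^{k/2}c_k^2,\label{box}\\
\Big|\iint h^kQ[w_k]\Big|&\les2^{-k/2}\|h^k\|\,c_k^2,\label{lag}\\
\Big|\int_0^\infty\!\!\iint\Box w_k\cdot Z_kw_k\;dk\Big|&\les\int_0^\infty\big(\eta^{\delta_1}\|\pr_kZ_k\|+2^{-k/2}\|Z_k\|\big)c_k^2\,dk .\label{fl}
\end{align}
\end{lemma}

\begin{proof}
By (c), the bound \eqref{box} holds for $Q(\psi,\psi)$. It persists after multiplication by $\SSS(\psi)$, because a bounded function with gradient in $L^2$ is a multiplier on $\dot H^s$ for $|s|<1$. Then \eqref{lag} follows from $Q[w]=\frac12\Box|w|^2-w\cdot\Box w$.

In \eqref{fl} we move one factor $R_k$ across $Z_k$. The function $[R_k,Z_k^\beta]\pr_\beta w_k$ has size $2^{-k}\|Z_k\|c_k$ in $L^2$ and $\|Z_k\|c_k$ in $H^1$. By \eqref{box} its contribution is acceptable. Since $R_k^2=-\pr_k(1-\Pi_k)$, an integration by parts in $k$ reduces \eqref{fl} to
\begin{equation}\label{fl2}
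\Big|\iint Z^\beta(1-\Pi_k)\pr_\beta\psi\cdot\Box\psi\Big|\les\eta^{\delta_1}\|Z\|c_k^2,\qquad k\ge0 .
\end{equation}
As $\SSS^a_{bc}(\psi)\pr_\beta\psi^a=0$, this integral equals $\iint Z^\beta Q(\psi^b,\psi^c)[\SSS^a_{bc}(\psi),\Pi_k]\pr_\beta\psi^a$. We expand it into the terms
\[
\mathcal T=\iint Z^\beta F\,[\SSS_{k_1},\Pi_k]\pr_\beta\psi_{k_2},\qquad F=Q(\psi_{k_3},\psi_{k_4}),\quad\SSS_{k_1}=P_{k_1}\SSS(\psi),
\]
and take $\|Z\|=1$. The commutator is a superposition of products of translates of $\SSS_{k_1}$ and $\pr\psi_{k_2}$, of total mass $\les2^{-(k-k_1)_+}$. Grouping $Z$ with $\SSS_{k_1}$ and using (a), (b) and (d), we get
\[
|\mathcal T|\les2^{-\frac\delta3[(k-k_1)_++(k_1-\min(k_3,k_4))_++(\max(k_1,k_3,k_4)-k_2)_+]}c_{k_1}c_{k_2}.
\]
We may also treat the two terms of the commutator separately, moving $\Pi_k$ onto $ZF$ in the second one. Then (a) and (b) give
\[
|\mathcal T|\les(1+|k_2-k|)2^{-\delta(k_2-k)_+}c_{k_1}c_{k_2}\sum_l\|P_lF\|_N .
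\]
The last sum is $O(1)$ by (c). By (c) and \eqref{env} it is also $O(2^{C|k_3-k_4|}\eta^{\delta/2})$. The four positive parts in the exponents together control $\Delta=\sum_i|k_i-k|$. A suitable geometric mean of the three bounds therefore gives $|\mathcal T|\les\eta^{\delta_1}2^{-\delta_1\Delta}c_{k_1}c_{k_2}$. We fix $\delta_0\ll\delta_1$ and sum to obtain \eqref{fl2}.
\end{proof}

To apply this to a wave map given on a small region, we extend its data.

\begin{lemma}\label{extend}
Let $O\Subset O'$ be fixed concentric discs or annuli. Suppose that the energy $A$ of $\phi$ in the collar $O'\setminus O$ at time $t_0$ is small. Then there are classical data $\psi[t_0]$ which equal $\phi[t_0]$ on $O$ and have energy $O(A)$ outside $O$. If $\chi=1$ on $O'$, then for $k\ge0$, with $P_0$ standing for $P_{\le0}$,
\begin{equation}\label{locenv}
c_k^2\les\sum_{l\ge0}2^{-\delta_0|k-l|}\|P_l(\chi\pr\phi)(t_0)\|_{L^2}^2+2^{-\delta_0k}A .
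\end{equation}
\end{lemma}

\begin{proof}
In each component of the collar choose a circle on which $\int|\pr_\theta\phi|^2d\theta\les A$. The oscillation of $\phi$ on it is $O(A^{1/2})$. Let $O''$ be the region bounded by these circles. Outside $O''$ take the harmonic extension of the boundary values, cut it off to a constant at a large radius, project it onto $\NN$, and take zero velocity. The harmonic extension is $O(A^{1/2})$ in $H^{3/2}$ modulo constants. After smoothing in an arbitrarily thin layer we have $\pr\psi(t_0)=1_{O''}\pr\phi(t_0)+g$, where $g$ has bounded support and $\|g\|_{H^{1/4}}\les A^{1/2}$. Since $1_{O''}$ is a multiplier on $H^s$ for $|s|<\frac12$, \eqref{locenv} follows.
\end{proof}

We have $\psi=\phi$ on the domain of dependence of $O$. On its compact subsets $R_k\psi=R_k\phi$ once $2^{-k}$ is smaller than the distance to the boundary. A first consequence is a version of the compactness result of \cite[\S5]{ST2}.

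\begin{lemma}\label{compact}
There is $\eps_1>0$ such that the following holds. Let $\phi_n$ be wave maps on a cube, with energy at most $A_n\le\eps_1$ at each time. Suppose that $\|X_n\phi_n\|_{L^2}^2=o(A_n)$, where $X_n$ converges smoothly to a timelike field. Then $A_n^{-1/2}\pr\phi_n$ is precompact in $L^2_{loc}$.
\end{lemma}

\begin{proof}
We have $e[f]\les Q[f]+C|X_nf|^2$. Lemma \ref{extend} and \eqref{lag} give, locally, $\int_L^\infty\iint\chi e[w_k]\,dk\les(2^{-L/2}+o(1))A_n$. The low frequency part $A_n^{-1/2}\Pi_L\nabla\phi_n$ is bounded in $H^1_{loc}$. The time derivative is recovered from $X_n\phi_n$.
\end{proof}

If $A_n\to0$, the limits solve the linear wave equation. Otherwise the limit of $\phi_n$ is a wave map invariant under the limiting field. For the fields we use, it is then a harmonic map of a flat or hyperbolic disc. Such a map is smooth \cite{H}, also across isolated points near which it has finite energy \cite{SU}.

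\section{A doubling inequality}\label{s:doubling}

A harmonic function on a punctured disc can be much larger near the puncture than near the boundary. For the field of a group of solitons the ratio is bounded, because bounded energy allows only poles of bounded order. The proof is a blow-up argument in the spirit of the three annuli lemma of \cite{Si}.

\begin{lemma}\label{doubling}
There is $q=q(E,\NN)$ with the following property. Let $\phi$ be a smooth wave map on $\{\frac12\le t\le2,\ z\le\frac12\}$, and put
\[
A=\iint_{1/4\le z\le1/2}|\pr\phi|^2,\qquad D=\iint|X\phi|^2 .
\]
If $\rho\le\frac14$ and the energy in $\rho/2\le z\le\frac12$ is less than $\eps_1$ at each time, then
\[
\iint_{3/4\le t\le3/2,\ \rho\le z\le1/4}|\pr\phi|^2\les\rho^{-q}(A+D).
\]
\end{lemma}

\begin{proof}
We work at one time $t_1\in[\frac34,\frac32]$, and take $t_1=1$ to fix the notation. Let $\mathfrak e(x,s)$ be the energy in the ball $B(x,s)$ at this time, and let
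\[
\mathfrak m=\sup_{s\le1/8}\frac1s\iint_{|t-t_1|\le s}|X\phi|^2 .
\]
We select \emph{cores} $B(x_i,\lambda_i)$ inductively. The next core is a ball of smallest radius $\lambda\le\frac1{100}$, centered at a point $x$ with $|x|\le\frac25$, such that $\mathfrak e(x,\lambda)\ge\eps_1$ and $|x-x_i|\ge10\lambda$ for all previous cores. The radii increase and the cores are disjoint, so there are at most $E/\eps_1$ of them. For a large irrational number $p$ put
\[
\ell(x)=10^{-4}\min\big(1,\min_i(|x-x_i|+\lambda_i)\big),\qquad W(x)=\prod_i(|x-x_i|+\lambda_i)^p .
\]
By the selection rule, $\mathfrak e(x,10\ell(x))<\eps_1$ for $|x|\le\frac25$. We claim that
\begin{equation}\label{F}
F(x):=W(x)\ell(x)^{-2}\mathfrak e(x,\ell(x))\les A+\mathfrak m,\qquad|x|\le\tfrac13 .
\end{equation}

Suppose that \eqref{F} fails along a sequence. Let $y_n$ be a maximum point of $F$, and put $\ell_n=\ell(y_n)$ and $a_n=\mathfrak e(y_n,\ell_n)$. Since $W\les\ell^2$, we have $A+\mathfrak m=o(a_n)$. In particular $A\to0$, and all the cores lie in $|x|\le0.3$. Rescale by $\ell_n$ around $(1,y_n)$. Call a core near if $|x_i-y_n|+\lambda_i=O(\ell_n)$. Its rescaled center and radius converge to $\bar x_i$ and $\bar\lambda_i$. By maximality and Lemma \ref{compact}, $a_n^{-1/2}\pr\phi_n$ converges strongly, away from the points $\bar x_i$ with $\bar\lambda_i=0$, to a nonzero limit $\pr v$. This limit is invariant under the limit of $X$. If $a_n\to0$ then $v$ is a harmonic function, and otherwise it is a multiple of a harmonic map.

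If $\ell_n\gtrsim1$, then $\pr v$ vanishes on an annulus because $A=o(a_n)$. This contradicts unique continuation. So $\ell_n\to0$, and the number $\nu$ of near cores is at least one. After a linear change of variables the metric for which $v$ is harmonic is Euclidean. The averages of $|\nabla v|^2$ on the limits of the balls $B(x,\ell(x))$ are bounded by $C\prod(|x-\bar x_i|+\bar\lambda_i)^{-p}$, the product being over the near cores.

If $a_n\gtrsim1$, we obtain a harmonic sphere with a branch point of order at least $p/2-2$ at infinity. By the Gauss--Bonnet formula, the branching orders of a harmonic sphere are bounded by a constant times its energy. This is a contradiction for $p$ large.

If $a_n\to0$, then all $\bar\lambda_i$ vanish. Indeed, on a near core with $\bar\lambda_i>0$ we have $\ell\approx\ell_n$ and $W\approx W(y_n)$, which would give $\eps_1\les a_n$. Thus each component of $\pr_1v-i\pr_2v$ is a rational function. It has at most $\lfloor p\nu/2\rfloor$ poles and vanishes at infinity to order at least $\lceil p\nu/2\rceil$. As $p$ is irrational, it is zero. This contradiction proves \eqref{F}.

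If $z\ge0.8\rho$, the hypothesis implies $|x-x_i|+\lambda_i\gtrsim\rho$ for all $i$. So the energy in $0.8\rho\le z\le0.3$ at time $t_1$ is $\les\rho^{-C}(A+\mathfrak m)$. By the weak type inequality for the maximal function, each time interval of length $\rho/20$ contains a time $t_1$ with $\mathfrak m\les D/\rho$. The energy inequality completes the proof.
\end{proof}

\section{Proof of the main proposition}\label{s:main}

We may assume that $\kappa_n(\tau)\le\eps'$ for $1\le\tau\le R_n$, where $\eps'$ is a small constant. Under this assumption we shall prove that
\begin{equation}\label{goal}
\kappa_n(\tau)+\mathfrak t_n(\tau)\les\tau^{-3/2}+o(1).
\end{equation}
Since $\tau\kappa_n(\tau)$ increases with $\tau$, \eqref{goal} gives $\kappa_n(\tau)\to0$. If the assumption failed along a subsequence, we could rescale to $1$ the largest $\tau$ with $\kappa_n(\tau)\ge\eps'$, and contradict this conclusion.

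Let $\chi$ be a cutoff to an annulus of radius $s$. Then $(\int\chi^2e)^{1/2}$ changes at a rate $\les s^{-1}\|\phi_t\|_{L^2(r\les s)}$. Hence, given $\eps>0$, we can choose $\eps_0$ and $\eps'$ so that
\begin{equation}\label{small}
\int_{s\le r\le2s}e(t,x)\,dx\le\eps\qquad\text{for }2\le s\le\eps R_n/10,\quad|t|\le s/\eps .
\end{equation}
The same energy is $o(1)$ when $s$ is comparable to $R_n$. We drop the index $n$.

\subsection*{The norms}
Let $\rho_0$ be a small absolute constant, $\rho=\rho_0/10$ and $\sigma=\delta_0/4$. For a large parameter $\Lambda$ put
\[
\alpha(s)=\frac{s^\sigma}{1+(s/\Lambda)^\sigma},\qquad\dot\alpha(s)=s\alpha'(s)\le\Lambda^{2\sigma}s^{-\sigma}.
\]
Let $\Omega=\{1\le r\le2,\ z\ge4\rho\}$. Let $\chi_0$ be supported in $\{\frac12<r<4,\ |z-1|<\frac12\}$ and equal to $1$ on $\Omega\cap\{|z-1|\le\frac15\}$. We define
\begin{align*}
d_0&=\iint_{1\le|t|\le2,\ z\le1/2}|X\phi|^2,\qquad f_0=\iint_{\Omega,\ z\ge5\rho}|\pr\phi|^2,\\
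n_0&=\int\|\chi_0\pr\phi\|_{H^{-\sigma/2}}^2dt+\iint_{\Omega,\ z\ge5\rho,\ |z-1|\ge1/10}|\pr\phi|^2,\\
Y_0&=\int_{10}^\infty\!\!\iint_\Omega\big(\dot\alpha(2^k)+\alpha(2^k)1_{|z-1|\ge1/20}\big)e[w_k]\,dk,\qquad Y_0'=\int_{10}^\infty\!\!\iint_\Omega\alpha(2^k)e[w_k]\,dk .
\end{align*}
We write $d_j,f_j,n_j,Y_j,Y_j'$ for the same quantities formed with $\phi(2^j\cdot)$. Note that $n_j$ is a weak norm near the light cones. This is necessary: a wave which runs along a cone contributes to $f_j$ at every scale, so $\sum f_j$ cannot be controlled. By Lemma \ref{doubling}, the energy in the inner zones $\rho'\le z\le5\rho$ is bounded by $C\rho'^{-q}$ times a sum of $n_i+d_i$ at the same time scale, as long as $\rho'\ge4\eps$.

Fix $\tau\ge1$, and put
\[
\theta(s)=\frac{s^{3/2}}{\tau^{3/2}+s^{3/2}},\qquad\theta_j=\theta(2^j),\qquad\omega_j=\theta_j(1-\theta_j).
\]
Sums are over $j_0\le j\le J$, where $2^{j_0}$ and $R_n/2^J$ are large constants. We have $\sum_{i\le j}\omega_i\approx\theta_j$. We write $\EE$ for any quantity bounded by $C(\tau^{-3/2}+o(1))$, where $C$ may depend on all the parameters except $\tau$ and $n$. Terms with $j$ at a bounded distance from $j_0$ or $J$ contribute $\EE$. Our aim is to bound
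\[
\Sigma=\sum\theta_j(n_j+d_j).
\]

\subsection*{High frequencies}
The multiplier below combines the $r^p$ fields of \cite{DR} with the gradient of a convex function.

\begin{lemma}\label{mult}
Let $\rho$ be small. For every positive $\Theta$ with $0\le s\Theta'(s)\le\frac74\Theta(s)$ there are a vector field $Z$ and a function $h$, linear in $\Theta$ and supported in $z\ge\rho$, such that
\[
B_Z[f]+hQ[f]\ge\frac cr\,1_{z\ge4\rho}\big(r\Theta'(r)+\Theta(r)1_{|z-1|\ge1/20}\big)e[f].
\]
\end{lemma}

\begin{proof}
For $Z=a(t,r)(\pr_t-\pr_r)$ a direct computation gives
\[
2B_Z[f]=(a_t+a_r)|f_t-f_r|^2+\Big(a_t-a_r+\frac{2a}r\Big)|\ang f|^2-\frac arQ[f].
\]
Take $a=\Theta(r)a_0(\xi)$, where $\xi=t/r$ and $a_0=(4+(\xi-1)^2)^{-1/20}$. Then
\[
r(a_t+a_r)=\Theta(1-\xi)a_0'+r\Theta'a_0,\qquad r(a_t-a_r)+2a=\Theta\big((1+\xi)a_0'+2a_0\big)-r\Theta'a_0 .
\]
The first expression is nonnegative, and $(1-\xi)a_0'\gtrsim a_0$ away from $\xi=1$. The second is at least $a/10$, since $|(1+\xi)a_0'|\le\frac3{20}a_0$. Add to this field its image under time reversal. The sum $Z^1$ has the required positivity. We multiply it by a cutoff in $z/\rho$ which vanishes for $z\le2\rho$ and equals $1$ for $z\ge3\rho$. This costs $O(\rho^{1/10}\Theta e[f]/r)$ in $2\rho\le z\le3\rho$.

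To compensate, let $F$ be convex and vanish on $[0,1]$, with $F(y)=e^{-1/(y-1)}$ just to the right of $1$, $F''>0$ on $(1,4)$, and $F(y)=y-c_0$ for $y\ge4$. Put $\Phi=\rho|t|F(z/\rho)$. In $|\xi|\le\frac12$, where $\Phi=r-c_0\rho r|\xi|$, replace $|\xi|$ by a smooth function. Then $\Phi$ is convex, up to an error $O(\rho/r)$ in its Hessian in $|\xi|\le\frac12$. The field $Z^2=\Theta(\Phi)Z_\Phi$ is associated to a convex increasing function of $\Phi$, so \eqref{hess} applies. In $2\rho\le z\le3\rho$ the Hessian term is $\gtrsim\Theta r^{-1}(|f_r+(r/t)f_t|^2+|\ang f|^2)$. This dominates $\Theta e[f]/r$ modulo $Q[f]$. So we add $M\rho^{1/10}Z^2$, with $M$ a large absolute constant. For $\rho$ small, the error it creates in $|\xi|\le\frac12$ is absorbed by $Z^1$.
\end{proof}

\begin{lemma}\label{high}
If $\eps$ is small in terms of $\Lambda$, then $\sum(\theta_jY_j+\omega_jY_j')\le C\Sigma+\EE$, with $C$ independent of $\Lambda$.
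\end{lemma}

\begin{proof}
Apply Lemma \ref{mult} with $\Theta(s)=\theta(s)\alpha(2^ks)$. Multiply the resulting field and function by a cutoff which vanishes for $2^kr\le2^9$ and equals $1$ for $2^kr\ge2^{10}$, and by a cutoff to $2^{j_0-1}\le r\le2^{J+2}$. Call the results $Z_k$ and $h^k$. They have compact support, so \eqref{stress} gives
\[
\iint\big(B_{Z_k}[w_k]+h^kQ[w_k]\big)=\iint\big(\Box w_k\cdot Z_kw_k+h^kQ[w_k]\big).
\]
We integrate in $k$. The left side controls the sum in the statement. The first cutoff involves only bounded relative frequencies and costs $C\Sigma$. The second costs $\EE$.

On the right we use a partition of unity. Consider a piece at $r\approx2^j$, and rescale it to $r\approx1$. It is supported in a short time interval within $|t|\les1/\rho$. In the rescaled variables
\[
\|Z_k\|+\|h^k\|\les\theta_j2^{\sigma k},\qquad\|\pr_kZ_k\|\les\theta_j\big(\Lambda^{2\sigma}2^{-\sigma k}+1_{k\le12}\big).
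\]
These bounds hold up to the edge $z=\rho$, since there all derivatives of $\Phi$ are $O(\Phi^{1-\epsilon})$ for every $\epsilon>0$. Apply Lemma \ref{extend} at a slightly earlier time $t_0$, on an annulus whose collars lie in $|z-1|\ge\frac1{10}$. By \eqref{small} the extension has energy $O(\eps)$. Choosing $t_0$ by averaging, and using \eqref{locenv} and Lemma \ref{doubling}, we get
\[
\int_0^\infty2^{-\sigma k}c_k^2\,dk\les\sum_{|i-j|\le C}(n_i+d_i).
\]
By Lemma \ref{flux} the piece contributes at most $C\theta_j(1+\eps^{\delta_1/2}\Lambda^{2\sigma})$ times this sum.
\end{proof}

\subsection*{The far field is self-similar}
Let $g(z)$ be a decreasing cutoff, equal to $1$ for $z\le\rho_0$ and to $0$ for $z\ge2\rho_0$. For $s>0$ let $H(s)$ be the sum of
\[
\int\TT_{0\beta}Z^\beta(s,x)\,dx,\qquad Z=g(z)(\pr_t-Z_\varrho),
\]
and of the same integral for the time reversed solution. Near the axis this is the energy minus the rest mass. Put $b_j=H(2^{j+1})-H(2^j)$. By \eqref{stress} and \eqref{mono}, $b_j$ is the space-time integral of $gt^2\varrho^{-3}|X\phi|^2$, plus terms supported where $g'\ne0$. Finally, let
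\[
G_j=\sum_{i\ge j}2^{-\sigma(i-j)/2}(n_i+d_i+Y_i)+\sum_{i<j}2^{-7(j-i)/4}(n_i+d_i+Y_i).
\]

\begin{lemma}\label{selfsim}
There is $C$ with the following property. Let $\nu>0$ and $L\ge1$. If $\Lambda$ is large, $\eps$ is small, and $j$ is at distance at least $1/\eps$ from $j_0$ and $J$, then
\[
n_j+d_j\le Cb_j+\nu G_j,\qquad f_j\le Cn_{j+m}+\nu(G_j+Y_j')\quad\text{for }0\le m\le L .
\]
\end{lemma}

\begin{proof}
Consider a sequence of cases with $\Lambda\to\infty$ and $\eps\to0$, rescaled so that $j=0$. Divide $\pr\phi$ by $G_0^{1/2}$ for the first inequality, and by $(G_0+Y_0')^{1/2}$ for the second. A subsequence converges in distributions on $\{r>0\}$ to a gradient $\pr v$. We have $\Box v=0$, by \eqref{wm} away from the cones and by \eqref{box} near them.

The low frequencies are equicontinuous in time by the equation, and the $Y_i$ control the high frequencies. So the convergence is strong in the norms $n_i$, and in $L^2_{loc}$ of $\{z>4\rho,\ z\ne1\}$. With the second normalization it is also strong in the norm $f_0$. The limit has the following bounds.
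\begin{itemize}
\item Near the cones, at scale $R\ge1$, the squared $L^2_tH^{\sigma/2}_x$ norm of the rescaled $\pr v$ is $O(R^{\sigma/2})$.
\item $n_i[v]\les2^{\sigma i/2}$ for $i\ge0$, and $n_i[v]\les2^{-7i/4}$ for $i\le0$.
\item In the zone $z\approx\rho'$ the bounds lose at most a factor $\rho'^{-q}$.
\end{itemize}

\emph{Step 1: each angular mode $v_\ell(t,r)$ is a polynomial in $t$.} This is a form of Rellich's lemma. By the bounds above, $\pr v_\ell$ is tempered in $t$. Let $\zeta\in C_c^\infty(\R\setminus\{0\})$, let $H_\ell$ be either of the Hankel functions, and put
\[
u(t,r)=\int e^{i\lambda t}H_\ell(|\lambda|r)\zeta(\lambda)\,d\lambda .
\]
This solves the same equation as $v_\ell$. For $r\ge1$, $u$ and its derivatives are $O(r^{-1/2}\langle|t|-r\rangle^{-m})$ for all $m$. The flux $\int(u_t\,\pr_rv_\ell+u_r\,\pr_tv_\ell)\,r\,dt$ is independent of $r$. Average it smoothly over $r\approx R$. Since $u$ oscillates at unit frequency in $x$, the first bound above shows that the average is $O(R^{-\sigma/4})$. So the flux is zero for all such $u$. Hence the Fourier transform of $v_\ell$ in $t$ is supported at $\lambda=0$.

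\emph{Step 2: the form of $v$.} Solving for the coefficients of the polynomial, we see that $v_\ell$ is a finite sum of terms $t^ar^b(\log r)^c$ with integer exponents. The bounds on $n_i[v]$ exclude every nonzero degree $a+b$. In degree zero the only polynomial solutions are $T_{|\ell|}(t/r)$, where $T_{|\ell|}$ is the Chebyshev polynomial, and $\log r$ when $\ell=0$. The bound near the axis gives $|\ell|\le q$. Up to a constant, therefore,
\[
v=a\log r+\sum_{1\le|\ell|\le q}a_\ell\,T_{|\ell|}(t/r)\,e^{i\ell\theta}.
\]

\emph{Step 3: $a=0$.} Here we use the homogeneity of $\NN$. Along a subsequence, $\phi$ converges in measure to a point $p\in\NN$ on compact subsets of $\{t>0,\ 0<z<\frac12\}$. Thus $a\in T_p\NN$. Test \eqref{noether} with $\chi(\varrho)g(z/\rho')$, where $\chi\in C_c^\infty(1,2)$ has nonzero integral. The gradient of $\varrho$ is parallel to $X$. So the term with $\chi'$ is $O(\rho'(d_0+d_1)^{1/2})$, by the Cauchy--Schwarz inequality. After normalization, the other term converges to $\langle K(p),a\rangle$ times a factor which stays away from zero as $\rho'\to0$. Hence $a$ is orthogonal to all Killing fields at $p$, and $a=0$.

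\emph{Step 4: conclusion.} Now $Xv=0$, and $v$ lies in a fixed finite dimensional space. So $f_0[v]$, $n_m[v]$ and $|v|^2:=\sum|a_\ell|^2$ are comparable, uniformly in $m$. This gives the second inequality.

For the first, the terms of $b_0$ containing $g'$ converge to those for $v$. The contribution of $Z_\varrho$ vanishes, because $Xv=Xg=0$. The contribution of $\pr_t$ is the flux of energy of $v$ into the support of $g$. The energy of $v$ with weight $(1-g)1_{z\le1}$ is constant in time, so this flux equals the flux through the light cone. There $T_{|\ell|}=\pm1$, and the flux is a positive multiple of $\sum\ell^2|a_\ell|^2$. The remaining part of $b_0$ controls the part of $d_0$ in $z\le\rho_0$. The rest of $d_0$ tends to zero by strong convergence, and $n_0$ tends to $n_0[v]\approx|v|^2$.
\end{proof}

\subsection*{End of the proof}
It remains to bound $H$ from below. Here we use both directions of time. For $2^j\le s\le2^{j+2}$ and $\chi=g(r/s)$ put
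\[
I(t)=\int\chi r^2e,\qquad V(t)=\int\chi\,\phi_t\cdot(x\cdot\nabla\phi),\qquad k(t)=\int\chi|\phi_t|^2 .
\]
By \eqref{stress}, $I'=-2V$ and $V'=-k$, up to terms supported where $\nabla\chi\ne0$. Let $a(s)=s^{-1}\int_{-s}^sk\,dt$, $\mathcal I(s)=(I(s)+I(-s))/2s^2$ and $\tilde f_j=\sum_{|i-j|\le C}f_i$. Integrating,
\begin{equation}\label{vir}
a(s)=\frac{V(-s)-V(s)}s+O(\tilde f_j),\qquad\mathcal I(s)=\frac{I(0)}{s^2}+\frac1{s^2}\int_{-s}^s(s-|t|)k\,dt+O(\tilde f_j).
\end{equation}
Expanding $Z_\varrho$ in $z$, we find
\[
H(s)=\frac{V(-s)-V(s)}s-\mathcal I(s)+O(\rho_0\mathcal I(s)),
\]
with an absolute constant in the last term. Put $a_j=a(2^j)$, and let $a_j'$ be the part of $a_j$ coming from $2^{j-1}\le|t|\le2^j$. Let
\[
\iota_j=4^{-j}\int_{r\le2^j}r^2e(0,x)\,dx\les4^{-j}+\sum_{i\le j+1}4^{i-j}f_i .
\]
Since $H(2^{J+1})=o(1)$, we obtain
\begin{equation}\label{one}
\sum_{i\ge j}b_i+\tfrac12a_j'\le C_0\rho_0a_j+C(\iota_j+\tilde f_j)+o(1).
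\end{equation}
Here and below $C_0$ is absolute. Next choose $s\in[2^{j+1},2^{j+2}]$ with $k(s)+k(-s)\le C_0a'_{j+2}$. Since $V^2\le2Ik$, \eqref{vir} gives
\begin{equation}\label{two}
a_j\le2^2a(s)\le C_0a'_{j+2}+C(\iota_j+\tilde f_j).
\end{equation}

We multiply \eqref{one} by $\omega_j$ and sum. For $\rho_0$ small, \eqref{two} absorbs the term $C_0\rho_0a_j$. The weights $\theta_j$ and $\omega_j$ change by a factor at most $2^{3/2}$ at each step, and $\frac32<\frac74<2$. Hence, by Lemma \ref{high},
\[
\sum\omega_j\iota_j\les\sum\omega_jf_j+\EE,\qquad\sum(\theta_jG_j+\omega_jY_j')\le C\Sigma+\EE .
\]
The first inequality of Lemma \ref{selfsim} now gives
\[
\Sigma+\sum\omega_ja_j\le C\sum\omega_jf_j+C\nu\Sigma+\EE .
\]
We average the second inequality over $0\le m\le L$, and use $\sum_{j\le i}\omega_j\les\theta_i$. This gives
\[
\sum\omega_jf_j\le C(L^{-1}+\nu)\Sigma+\EE .
\]
The constants $C$ do not depend on $L$, $\nu$ or $\Lambda$. We choose $L$ large and $\nu$ small, then $\Lambda$, then $\eps$, and conclude that $\Sigma+\sum\omega_ja_j\le\EE$. Finally, $\kappa_n(\tau)\les\omega_ja_j+\EE$ for a $j$ with $2^j\approx\tau/\rho_0$, and $\mathfrak t_n(\tau)\les\Sigma+\EE$ by the energy inequality. This proves \eqref{goal} and the Main Proposition. \qed

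\section{Resolution inside the cone}\label{s:inside}

We first show that a concentration which moves with constant velocity consists of solitons at any prescribed time.

\begin{proposition}\label{line}
Let $|v|<1$ and $X_v=\pr_t+v\cdot\nabla$. Let $\phi_n$ be smooth wave maps of bounded energy on $\{|t|,|x|\le1\}$. Suppose that $X_v\phi_n\to0$ in $L^2$, and that $\pr\phi_n\to0$ in $L^2_{loc}$ away from the line $x=vt$. Then, along a subsequence, $\pr\phi_n(0)$ differs by $o(1)$ in $L^2(|x|\le\frac12)$ from a sum of solitons of velocity $v$. Their centers and scales tend to zero and are decoupled as in the Main Theorem.
\end{proposition}

\begin{proof}
Let $\mathfrak E$ be the limit of the energy in $|x|\le\frac12$ at $t=0$. Let $\eps_2$ be small in terms of $\eps_0$, $\eps_1$ and $v$. If $\mathfrak E\le2\eps_2$, then $\mathfrak E=0$ by Lemma \ref{compact}. We argue by induction on $\mathfrak E$, in steps of $\eps_2/2$.

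Let $B(x_n,\lambda_n)$ be a smallest ball outside which the energy in $|x|\le\frac12$ at $t=0$ is at most $\eps_2$. Then $x_n\to0$ and $\lambda_n\to0$. Rescale by $\lambda_n$ around $(0,x_n)$, and pass to the rest frame of $v$. By the energy inequality, the Main Proposition applies after a bounded dilation, with $R_n\approx1/\lambda_n$. Returning to the original frame, we learn that the rescaled maps satisfy $X_v\phi_n\to0$ in $L^2_{loc}(\R^{2+1})$, and that no energy escapes to infinity on $t=0$.

By conservation of energy in the rest frame, the limit of the energy density is invariant under $X_v$. By Lemma \ref{compact}, $\pr\phi_n$ converges strongly to $\pr U$ away from finitely many lines parallel to $X_v$, where $U$ is a soliton or a constant. This convergence also holds on $t=0$, since $\pr\phi_n$ is weakly equicontinuous in time and the local energies are equicontinuous. Each line carries energy at most $\mathfrak E-\eps_2/2$, for otherwise a smaller ball could have been chosen. Rescale around each line by a factor which tends to zero slowly enough. The hypotheses of the proposition hold again, and the induction hypothesis applies.
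\end{proof}

Now let $\phi$ be as in the Main Theorem, and define
\[
D(T)=\int_{T/4}^{16T}\!\int_{z\le1}|X\phi|^2\,dx\,\frac{dt}t .
\]
Let $\mathcal F(t_1,t_2)$ be the flux of energy through the cone between $t_1$ and $t_2$. It tends to zero as $t_2\to0$. Following \cite{ST2}, we use $Z_\varrho$ with its vertex moved to $t=-\epsilon$. Put
\[
\Gamma_\epsilon=\Big(\frac{t+\epsilon+r}{t+\epsilon-r}\Big)^{1/2},\qquad m_\epsilon(t)=\int_{z\le1}(\Gamma_\epsilon e_++\Gamma_\epsilon^{-1}e_-)\,dx,\qquad X_\epsilon=\pr_t+\frac{x\cdot\nabla}{t+\epsilon}.
\]
By \eqref{stress} and \eqref{mono},
\begin{equation}\label{mass}
m_\epsilon(t_2)+\int_{t_1}^{t_2}\!\!\int_{z\le1}|X_\epsilon\phi|^2\frac{dx\,dt}{t+\epsilon}\le m_\epsilon(t_1)+(\sup\Gamma_\epsilon)\,\mathcal F(t_1,t_2).
\end{equation}
Taking $t_1=\epsilon=\gamma t_2$, we get
\begin{equation}\label{eplus}
\limsup_{t\to0}\int_{1-\gamma\le z\le1}e_+\,dx\les\gamma^{1/2}.
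\end{equation}
We may also let $\epsilon=\beta t$ depend on time. Since $\pr_\epsilon\Gamma_\epsilon\le0$ and $\pr_\epsilon\Gamma_\epsilon^{-1}\les\beta^{-1/2}t^{-1}$, this adds at most $C\beta^{1/2}\log(t_2/t_1)$ to the right of \eqref{mass}. The other terms on the right are $O(\beta^{-1/2})$. With $\beta=1/J$ we find that, for any $J$ consecutive values of $j$,
\begin{equation}\label{half}
\sum D(2^jT)\les J^{1/2}.
\end{equation}

The next lemma is essentially contained in \cite{ST2,G}.

\begin{lemma}\label{rays}
Suppose that $T_n\to0$ and $D(T_n)\to0$, and let $\phi_n=\phi(T_n\cdot)$. There are a subsequence and a finite set $\mathcal V\subset\{|v|\le z_*\}$, $z_*=z_*(E,\NN)<1$, such that $\pr\phi_n\to0$ in $L^2_{loc}$ of $\{\frac14<t<16,\ z<1,\ x/t\notin\mathcal V\}$.
\end{lemma}

\begin{proof}
Pass to limits of $\TT^{\alpha\beta}[\phi_n]$ and $Q[\phi_n]$ as measures in the open cone, and call the latter $\mu$. Since $X\phi_n\to0$, we have $(1-z^2)\TT^{00}\le\mu\le2\TT^{00}$. The identity \eqref{stress} for $Z_\varrho$ says in the limit that $\mu Z_\varrho$ is divergence free. That is, $\mu=dt\otimes\mu_0(dy)$ in the variables $t$ and $y=x/t$.

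Test $\pr_\alpha\TT^{\alpha\beta}=0$ with $(x-vt)^i$ times a cutoff shrinking to the ray $x=vt$. We find that on this ray $\TT^{\alpha\beta}=E_v(1,v)\otimes(1,v)\,dt$, where $2(1-|v|^2)E_v=\mu_0(\{v\})$. In its rest frame the ray carries the energy $M_v=E_v(1-|v|^2)^{1/2}$. The rest of $\TT^{00}$ has mass $o(s)$ in a cube of size $s$ centered on the ray. So Lemma \ref{compact} applies near every ray with $M_v<c\eps_1$. Since $\sum E_v\le E$, the other rays form a finite set $\mathcal V$, and satisfy $1-|v|^2\ge(c\eps_1/E)^2$.

Away from these rays $\phi_n$ converges strongly to a harmonic map $u(y)$ of the hyperbolic disc, with $\int|\nabla_yu|^2dy<\infty$. Let $\zeta$ be the conformal coordinate, for which $|y|=2|\zeta|/(1+|\zeta|^2)$. Then $\int|\pr_{|\zeta|}u|^2(1-|\zeta|)^{-1}d\zeta<\infty$. By the Pohozaev identity on circles, the same holds for the full gradient. So $u$ is constant on the boundary, and its extension by this constant is weakly harmonic. By regularity and unique continuation, $u$ is constant.
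\end{proof}

In the situation of Lemma \ref{rays} we have $X_v\phi_n\to0$ near each ray, so Proposition \ref{line} applies. Thus Proposition \ref{inside} follows from the next lemma.

\begin{lemma}\label{noburst}
$D(T)\to0$ as $T\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of finite sums of energies of harmonic spheres in $\NN$. It is closed, by the energy identity \cite{P}. It is countable, because $\NN$ is real analytic and the energy is therefore locally constant on the space of harmonic maps \cite{Si}. (For a round sphere, $\mathcal M\subset4\pi\mathbf N$.)

Fix $z_1\in(z_*,1)$ and let $M(T)=\int_{z\le z_1}(\Gamma_0e_++\Gamma_0^{-1}e_-)(T,x)\,dx$. In the situation of Lemma \ref{rays}, $M(T_n)\to\sum M_v$, and this lies in $\mathcal M$ by Proposition \ref{line}. Also $\int_{z_1\le z\le1}e_+(T_n)\to0$, by \eqref{eplus}. Hence $m_{\beta T_n}(T_n)\le M(T_n)+C\beta^{1/2}+o(1)$ for each fixed $\beta$.

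Let $\nu>0$, and take $\beta=c\nu^2$. By compactness there is $d>0$ such that every small $T$ with $D(T)\le d$ satisfies
\[
\operatorname{dist}(M(T),\mathcal M)\le\nu,\qquad m_{\beta T}(T)\le M(T)+\nu .
\]
Call such a scale good. By \eqref{half}, every $J=J(d)$ consecutive dyadic scales include a good one. If $T$ is good and small, and $T<T'\le2^{2J+10}T$, then \eqref{mass} with $\epsilon=\beta T$ gives
\[
M(T')+c\int_T^{T'}\!\!\int_{z\le1}|X\phi|^2\frac{dx\,dt}t\le M(T)+3\nu .
\]

Suppose that $D\ge d_*>0$ at arbitrarily small scales. Since $\mathcal M$ is closed and nowhere dense, there is $\gamma>0$ such that every subinterval of $[0,CE]$ of length $cd_*/4$ contains an interval of length $\gamma$ disjoint from $\mathcal M$. Take $\nu\ll\gamma$. As $T$ increases through the good scales, $M(T)$ stays within $\nu$ of $\mathcal M$ and rises by at most $3\nu$ at each step. So it never crosses such an interval upwards. But each scale with $D\ge d_*$ forces it to cross one downwards. This can happen only finitely many times, which is a contradiction.
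\end{proof}

\section{No energy remains on the cone}\label{s:null}

We prove Proposition \ref{null}. Energy near the cone has frequency much higher than $1/t$. We show that, as $t$ increases, it can neither leave the neighborhood of the cone nor move to low frequencies. It would then be present at arbitrarily high frequencies at a fixed positive time, where $\phi$ is smooth. The multiplier is a propagation observable of the kind used in \cite{Gf}.

Let $D^e(T)$ be the integral of $(|X\phi|^2+(z-1)e)/t$ over $\{T/4\le t\le16T,\ 1\le z\le10\}$. For a decreasing function $\vartheta$,
\[
\frac d{dt}\int\vartheta(z)e\,dx=\frac1t\int|\vartheta'(z)|\big((z-1)e+2e_+\big)dx .
\]
Taking $\vartheta$ linear on $[1,11]$ and constant elsewhere, we see that $\sum_jD^e(2^jT)\les1$ over all small scales, and that the tails of this sum tend to zero.

\subsection*{Local extensions}
Let $\phi^T=\phi(T\cdot)$, and let $T\to0$. By Lemmas \ref{rays} and \ref{noburst}, \eqref{ext} and \eqref{eplus}, on compact subsets of $\{t>0,\ z>z_*\}$ the energy of $\phi^T$ concentrates on $z=1$, and $\int e_+[\phi^T]\,dx\to0$. Both statements are uniform in $t$. Apply Lemma \ref{extend} on an annulus which contains the circle $z=1$. On a short fixed time interval, the extension $\psi$ has energy $o(1)$ outside the region where $\psi=\phi^T$, by the energy inequality. So it has the same two properties on all of $\R^2$.

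We claim that its dispersion tends to zero. Otherwise $|P_k\psi(t,x)|\ge c$ along a sequence, and after rescaling around $x$ by $2^{-k}$ the gradients have a nonzero weak limit $\nabla u\in L^2$. If $k$ is bounded above, the rescaled energy concentrates on sets whose measure tends to zero, and $\nabla u=0$. If $k\to\infty$, then $x$ approaches the circle, and $\ang$ converges to a constant direction in which the derivative of $u$ vanishes. Again $\nabla u=0$. This proves the claim. Therefore $\psi$ exists on the whole interval, and Lemma \ref{flux} applies to it with $\eta=o(1)$.

Let $F(z)$ be smooth and convex on $[0,2]$, with $F(1)=1$, and $F=0$ for $z\le z_1$ and for $z\ge3$. Let $\chi(z)$ be a cutoff supported in $(z_*,5)$ and equal to $1$ on a neighborhood of $[z_1,3]$. Put $Z=Z_\Phi$ with $\Phi=tF(z)$, and $\mathfrak d[f]=|1-z|e[f]+e_+[f]$. Then
\begin{equation}\label{dens}
\TT_{0\beta}[f]Z^\beta=Fe[f]+F'\big((1-z)e[f]-2e_+[f]\big)\ge\chi^2\big(e[f]-C\mathfrak d[f]\big).
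\end{equation}
The defect $\mathfrak d$ is small at high frequencies. Indeed,
\[
Q[f]=|\ang f|^2+(1-z^2)|f_r|^2-Xf\cdot(f_t-zf_r).
\]
Apply this to $w_k=R_k\phi^T$ and use \eqref{lag}. Commuting $X$ and $(z-1)_+^{1/2}$ with $R_k$, we get for large $k_0$
\begin{equation}\label{defect}
\int_{k_0}^\infty\!\!\int_{1/2}^8\!\int\chi^2\mathfrak d[w_k]\,dx\,dt\,dk\les(D+D^e)(T)^{1/2}+2^{-k_0/2}.
\end{equation}

\subsection*{The moving threshold}
Let $T_n\to0$. Fix a small $t_0$ and a large $W_0$. Let $\beta$ be smooth and increasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[\frac34,\infty)$. Put
\[
W(t)=W_0+\log_2\frac t{T_n},\qquad a(t,k)=\beta\Big(\frac{k+\log_2t}{W(t)}\Big),\qquad b=\pr_ka .
\]
Then $0\le b\les W^{-1}$ and $t\pr_ta\approx b$. All derivatives of $b$ in $k$ and $\log t$ are $O(W^{-2})$. With $w_k=R_k\phi$, define
\[
\mathcal H(t)=\int a(t,k)\int\TT_{0\beta}[w_k]Z^\beta\,dx\,dk .
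\]
We compute $\mathcal H'$ by \eqref{stress}, and integrate it against a smooth partition of unity in $\log t$. Consider the piece at $t\approx2^jT_n$, $j\ge0$, where $W\approx W_j=W_0+j$. Write $D_j$ and $D_j^e$ for $D$ and $D^e$ summed over the neighboring dyadic scales, and put
\[
\mathcal B_j=\int_{2^jT_n}^{2^{j+1}T_n}\!\!\iint b\,\chi^2e[w_k]\,dx\,dk\,\frac{dt}t\les W_j^{-1},\qquad r_j=W_j^{-1}(D_j+D_j^e)^{1/2}+W_j^{-2}.
\]
There are three contributions.
\begin{enumerate}
\item By \eqref{dens} and \eqref{defect}, the terms with $\pr_ta$ add up to at least $c\sum\mathcal B_j-C\sum r_j$.
\item By \eqref{hess}, $B_Z[w_k]$ is nonnegative for $z\le2$, modulo $Q[w_k]$. The multiple of $Q[w_k]$ costs $O(2^{-W_j/4})$, by \eqref{lag}. The region $2\le z\le3$ costs $O(D_j^e+2^{-W_j/4})$.
\item For $\Box w_k\cdot aZw_k$ we use \eqref{fl} on short time intervals, with the extensions constructed above. In \eqref{locenv} we take the cutoff $\chi$, and choose the initial time by averaging. Since $b$ varies by $O(W^{-2})$ per unit step, this term is at most $C\eta^{\delta_1}\sum_{|i-j|\le C}\mathcal B_i+CW_j^{-2}$.
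\end{enumerate}
If $t_0$ is small then so is $\eta$, and (3) is absorbed by (1), apart from end terms of size $O(W_0^{-1})$. By \eqref{half}, the sum of $(D_j+D_j^e)^{1/2}$ over $J$ consecutive indices is $O(J^{3/4})$. Hence $\sum_jr_j\les W_0^{-1/4}$. This is the reason for spreading the threshold over a band of growing width.

Let $\vartheta\in C_c^\infty(1,2)$ be nonnegative with integral one. We have shown that
\begin{equation}\label{H}
\int\vartheta(t)\mathcal H(T_nt)\,dt\le\int\vartheta(t)\mathcal H(t_0t)\,dt+CW_0^{-1/4}+C\sum_{2^j\le Ct_0}D^e(2^j).
\end{equation}
Let $n\to\infty$. At times near $t_0$ we have $W\to\infty$ and $\phi$ is smooth, so the first term on the right tends to zero. At times near $T_n$, the weight $a$ equals $1$ above a bounded relative frequency. The functions $\chi\pr\phi^{T_n}(t)$ tend to zero in $L^1$, so their low frequency parts tend to zero in $L^2$. By \eqref{dens} and \eqref{defect}, the left side of \eqref{H} is therefore at least
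\[
\iint\vartheta\chi^2e[\phi^{T_n}]\,dx\,dt-C2^{-W_0/4}-o(1).
\]
Letting $W_0\to\infty$ and $t_0\to0$, we conclude that this integral tends to zero. The energy $\int\chi^2e[\phi^{T_n}]\,dx$ is constant on $1\le t\le2$ up to $o(1)$, because the energy on the support of $\chi'$ tends to zero. Since $T_n$ was arbitrary, Proposition \ref{null} follows. This completes the proof of the Main Theorem. \qed

\begin{remark}\label{global}
Section \ref{s:inside} uses the limit $t\to0$ only through the fact that $\mathcal F(T,CT)\to0$. This also holds as $T\to\infty$. So Proposition \ref{inside} is true for a global solution and every sequence $t_n\to\infty$. We have not identified the radiation which such a solution leaves near the cone.

The homogeneity of $\NN$ was used twice: through its analyticity in Lemma \ref{noburst}, and to exclude the term $a\log r$ in Lemma \ref{selfsim}. That term describes a long geodesic neck joining two solitons. We do not know whether such necks can carry energy for a general compact target.
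\end{remark}

\end{document}
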